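# Symplectic classification of Milnor fibres of corank two singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two isolated hypersurface singularities of corank at most two and dimension at least three have symplectomorphic Milnor fibres if and only if the plane curve singularities which they stabilise are topologically equivalent. In dimension three, this classifies the Milnor fibres of all isolated compound $A_k$ singularities. The proof recovers the Fukaya–Seidel category from a $\mathbb C^*$-symmetry of the Fukaya category of the fibre, and then recovers the curve from its Fukaya–Seidel category. As an application, we obtain topologically equivalent singularities whose Milnor fibres are not symplectomorphic.

## 1. Introduction

Let $g:(\mathbb C^{n+1},0)\to(\mathbb C,0)$ be a holomorphic germ with an isolated critical point. Its Milnor fibre is a Liouville domain, whose completion is a symplectic manifold depending only on $g$.

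**Question 1.** *When do two singularities have symplectomorphic Milnor fibres?*

For $n=1$, only the genus and the number of ends survive, so that $x^2+y^7$ and $x^3+y^4$ have the same Milnor fibre. We answer Question 1 for $n\geq3$ and all singularities whose Hessian has corank at most two. By the splitting lemma, these are the germs
$$f(x,y)+z_1^2+\dots+z_{n-1}^2, \tag{1}$$
where $f$ is an isolated plane curve singularity. For $n=3$, they are the isolated compound Du Val singularities of type $cA$. We write $V_n(f)$ for the completed Milnor fibre of (1), $\mathcal F(V_n(f))$ for its compact Fukaya category, and $\mathrm{FS}(f)$ for the Fukaya–Seidel category of $f$.

Question 1 is the filled version of the problem, pursued in [McL, EL], of how much of a singularity is retained by its contact link. Most results on either problem come from closed Reeb orbits. They were used to distinguish Brieskorn manifolds in [Ust, KvK, Ueb], and McLean [McL] showed that they detect the minimal discrepancy. Evans and Lekili [EL] distinguished the links in several families of compound Du Val singularities by means of a bigrading on symplectic cohomology, and Adaloglou, Pasquotto and Zanardini [APZ] carried this out for quasi-homogeneous $cA$ singularities. Further computations appear in [GS]. These classification results all concern quasi-homogeneous singularities. Among plane curves this is a narrow class, which excludes every branch with more than one Puiseux pair.

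For general curves, there is a parallel reconstruction problem. The A'Campo–Gusein-Zade diagram of a real morsification determines the topological type of $f$ [BK, LS], but it depends on a special basis of vanishing cycles. The Euler form of $\mathrm{FS}(f)$ is the Seifert form, which does not determine the topological type [DM]. Recently, Casals [Cas] recovered the integral monodromy module from the mutation class of the quiver of a malleable divide, and hence the topological type when $f$ is irreducible. Our main result places no restriction on $f$.

**Theorem 1.1.** *Let $f$ and $f'$ be isolated plane curve singularities, and let $n\geq 3$. The following are equivalent.*

1. *$f$ and $f'$ have the same topological type.*
2. *$V_n(f)$ and $V_n(f')$ are symplectomorphic.*
3. *$\mathcal F(V_n(f))$ and $\mathcal F(V_n(f'))$ are equivalent as triangulated categories.*
4. *$\mathrm{FS}(f)$ and $\mathrm{FS}(f')$ are equivalent as triangulated categories.*

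**Remark 1.2.** No condition at infinity is imposed in (2). We do not treat $n=2$, and we do not claim that the contact link alone determines $f$.

In particular, the Milnor fibre of a $cA$ threefold singularity determines the multiplicity of $f$, the Puiseux pairs of its branches, and their intersection numbers. It therefore detects whether there is a small resolution, since this happens exactly when all branches of $f$ are smooth [Kat]. It also sees more than the topology of the Milnor fibration.

**Corollary 1.3.** *For every $n\geq3$, there are isolated hypersurface singularities in $\mathbb C^{n+1}$ with isotopic links and isomorphic smooth Milnor fibrations, whose Milnor fibres are not symplectomorphic.*

### 1.1. Strategy of proof

The starting point is the method by which Habermann [Hab], following Lekili and Ueda [LU], proved mirror symmetry for Milnor fibres of invertible curve singularities. If $A$ is the directed algebra of a basis of vanishing cycles, then their full Floer cohomology algebra is the trivial extension
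$$A\oplus A^\vee[-n]. \tag{2}$$
The Fukaya category is then a point in the moduli space of $A_\infty$-structures on (2). The group $\mathbb C^*$ acts on this space and fixes the formal structure. In [Hab], the Fukaya category is found from $A$ by locating this point, which is not the fixed one.

We run the argument backwards. After two stabilisations, the point is the fixed one [Sei10], so that $\mathbb C^*$ becomes a symmetry of the category. A symplectomorphism $V_n(f)\cong V_n(f')$ provides two such symmetries. An open orbit argument shows that the vanishing cycles of $f'$ are equivariant for the symmetry coming from $f$. We then show that the resulting weight grading on their algebra is the standard one, and Happel's theorem on repetitive algebras gives $\mathrm{FS}(f)\simeq\mathrm{FS}(f')$. The idea of making rigid Lagrangians equivariant is Seidel's [Sei12]. Gradings are compared for related purposes in [AO, Cas].

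To recover $f$ from $\mathrm{FS}(f)$, we return to the Milnor fibre of the curve and, as in [Hab], describe it by an explicit gluing. Every full exceptional sequence in $\mathrm{FS}(f)$ gives simple closed curves whose Dehn twists multiply to the monodromy. We construct a sequence whose morphisms and compositions force the surface to be a disc with bands attached in a prescribed order. Such surfaces are Rudolph's baskets [Rud], and the ambiguity which we have to exclude is the mutation of chord diagrams studied in [CL].

### 1.2. Structure of paper

Section 2 computes a directed algebra for each topological type, and constructs the exceptional sequence. Section 3 shows that this sequence determines the Milnor fibre of the curve together with its monodromy. Section 4 recovers $\mathrm{FS}(f)$ from $\mathcal F(V_n(f))$. Theorem 1.1 and Corollary 1.3 are proved in Section 5.

### 1.3. Conventions

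Categories and functors are $\mathbb C$-linear, and Fukaya categories are $\mathbb Z$-graded. By $\mathcal F(V)$ we mean the split-closed derived category of closed exact Lagrangian branes, as in [Sei08]. We write $\operatorname{Hom}^*$ for the sum of the morphism spaces of all degrees. In an exceptional sequence, there are no morphisms from later objects to earlier ones. The twist functor of a spherical object $X$ is $T_X$, and the Dehn twist about a curve $c$ is $\tau_c$. The Milnor number of $f$ is $\mu$, its multiplicity is $N\geq2$, and $m=N-1$.

## 2. Directed algebras of plane curve singularities

In this section, we choose a convenient representative of each topological type and compute its Fukaya–Seidel category.

A distinguished basis of vanishing cycles spans a full $A_\infty$-subcategory $\mathcal B$ of the Fukaya category of the Milnor fibre. If $\mathcal A\subset\mathcal B$ is the directed subcategory, then $\mathrm{FS}(f)=H^0\mathrm{Tw}\,\mathcal A$. This is independent of the basis [Sei08].

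**Lemma 2.1.** *The symplectomorphism type of $V_n(f)$ and the category $\mathrm{FS}(f)$ depend only on the topological type of $f$.*

*Proof.* Topologically equivalent plane curve singularities are joined by a family with constant $\mu$ and $N$. For $n\geq2$, a generic hyperplane section of (1) has type $A_{N-1}$, and further generic sections have type $A_1$. The family and its stabilisations are therefore $\mu^*$-constant. By [Tei], they are Whitney equisingular, and so have uniform Milnor balls. The Milnor fibres then form a smooth family of Liouville domains, along which a distinguished basis can be transported. ∎

### 2.1. Real morsifications

Suppose that $f$ has $r$ branches, all real. A small real deformation of the curve with $\delta=(\mu+r-1)/2$ real transverse double points is a *real morsification*. It has no other singular points in the Milnor ball. The critical points of its equation are the nodes, together with one non-degenerate extremum in each bounded region [AC75, GZ]. Its real locus is called a *divide*.

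Following [FPST], we call a divide *scannable* if it has the following form. Over a segment $[x_-,x_+]$, it consists of $N$ graphs, which cross in pairs at distinct values of $x$. At either end, some pairs of neighbouring graphs join at a vertical tangency, and the others continue disjointly to the boundary. For $1\le i\le m$, *row $i$* is the space between the $i$-th and $(i+1)$-st graphs from the bottom.

The next lemma combines Gusein-Zade's Chebyshev polynomials [GZ] with A'Campo's blowing down construction [AC75].

**Lemma 2.2.** *Every topological type has a representative with a scannable divide, in which the rows of the nodes, read from left to right, contain the consecutive string*
$$\mathbf h=(1,\dots,m)(1,\dots,m-1)\cdots(1,2)(1).$$

*Proof.* Characteristic exponents and orders of contact can be realised by Puiseux polynomials with non-negative coefficients. We may therefore take the branches to be $x=t^{n_j}$, $y=x\psi_j(t)$, where the $\psi_j$ are real polynomials and $\sum n_j=N$. Let $\eta_1,\dots,\eta_N$ be the Puiseux series $\psi_j(x^{1/n_j})$, and put $\kappa_{kl}=\operatorname{ord}_x(\eta_k-\eta_l)\geq0$. The intersection number of $f$ with $\partial_yf$ is
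$$\sum_{k\neq l}(\kappa_{kl}+1)=\mu+N-1. \tag{3}$$

Fix a small $\epsilon>0$. On the $j$-th branch, put $s=\epsilon^{1/n_j}$. In both $x$ and $\psi_j$, replace each power $t^e$, $e\geq1$, by the polynomial $C_e(t)$ defined by $C_e(u+s^2/u)=u^e+(s^2/u)^e$. Over $x=2\epsilon\cos\theta$, all $N$ values of the deformed $\psi$ are real, and they equal
$$2\operatorname{Re}\eta_k(\epsilon e^{i\theta})-\eta_k(0).$$
If $\kappa_{kl}=0$, the difference of the $k$-th and $l$-th values never vanishes. Otherwise it is $2\epsilon^{\kappa_{kl}}\big(\operatorname{Re}(ce^{i\kappa_{kl}\theta})+o(1)\big)$, where $c\neq0$ and the error is small in $C^1$. It thus has $2L\kappa_{kl}$ zeros, all simple, in a period $2\pi L$, where $L=\operatorname{lcm}(n_j)$.

Now set $y=(x-x_0)\psi$, for a generic $x_0\in(-2\epsilon,2\epsilon)$, and let $y_1(\theta),\dots,y_N(\theta)$ be its values. Translation of $\theta$ by $2\pi$ permutes them. By (3), the differences $y_k-y_l$ with $k<l$ have a total of $\mu+N-1$ zeros in $[0,2\pi)$, and these are simple. This persists under small real perturbations of the polynomials $y(t)$.

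Over $x_0$, all $N$ graphs pass through one point with distinct slopes. Order them by decreasing slope. Perturb $y(t)$ so that they are raised there by small amounts $b_1\gg b_2\gg\dots\gg b_N>0$. The first graph then crosses all the others, after which the second crosses those remaining, and so on. This produces $\mathbf h$. A further generic perturbation removes triple points, gives the nodes distinct $x$-coordinates, and separates the values of $y$ at distinct parameters over $x=\pm2\epsilon$.

The zeros at $\theta=0,\pi$ now correspond exactly to the $N-r$ critical points of the polynomials $C_{n_j}$, which are the vertical tangencies. Every node accounts for two of the remaining zeros. There are therefore $\frac12(\mu+N-1-(N-r))=\delta$ nodes, and we have a real morsification with a scannable divide. ∎

By Lemma 2.1, we may assume from now on that $f$ is such a representative.

### 2.2. The directed algebra

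The A'Campo–Gusein-Zade diagram $\Gamma$ has a vertex $\bullet$ for each node, and a vertex $\ominus$ or $\oplus$ for each bounded region, according to the sign of the equation there. A node is joined to the regions which have a corner at it, and two regions are joined when they share an edge of the divide. We fill in every triangle $\ominus\bullet\oplus$ of pairwise adjacent vertices.

For a scannable divide, each vertex lies in a row, and has an *extent*, namely its projection to the $x$-axis. This is a point for a node and an open interval for a region. The regions in one row have the same sign, which alternates between rows. Two vertices in one row are adjacent when they are consecutive. Two vertices in neighbouring rows are adjacent when their extents meet. There are no other edges, and no multiple edges.

**Lemma 2.3.** *There is a distinguished basis for which $\mathcal A$ is an algebra $A$ concentrated in degree zero. A basis of $A$ consists of idempotents $e_v$, one for each vertex of $\Gamma$, and one element for each edge, directed according to $\ominus<\bullet<\oplus$. The product along each triangle is non-zero.*

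*The algebra $A$ is connected. In any $\mathbb Z$-grading of $A$ for which the $e_v$ have weight zero, the edge from $u$ to $v$ has weight $h(v)-h(u)$, for some integer-valued function $h$.*

*Proof.* We use the following description of the Milnor fibre $F$ [AC75, AC99, GZ]. There is an annulus for each node and a twisted band for each compact edge of the divide. The bands at a node are attached alternately to the two sides of its annulus. The vanishing cycle of a node is the core of the annulus. That of a region runs along the bands surrounding it, and crosses a core at each corner. Two such cycles cross once in a common band. These curves form a distinguished basis in the order $\ominus,\bullet,\oplus$.

The crossings thus correspond to the edges of $\Gamma$. The complementary components which do not meet $\partial F$ are triangles, one for each triangle of $\Gamma$, oriented so as to contribute to the directed product; compare [Sei01, Joh]. No two of them share a side. A holomorphic polygon cannot enter a component meeting $\partial F$, and its interior maps openly, so these triangles are the only polygons.

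Let $Z$ be the union of the curves and the triangles. Every component of $F\setminus Z$ meets $\partial F$, so $H_1(Z)\to H_1(F)$ is injective. Hence the vanishing cycles span $H_1(Z)$. The quotient of $H_1(Z)$ by their span is $H_1(\Gamma)$, which therefore vanishes.

The degrees of the crossings form a $1$-cocycle on $\Gamma$, so they can all be made zero by shifting the vanishing cycles. The weights of any grading of $A$ form a $1$-cocycle as well, which gives the last assertion. Finally, the Dynkin diagram of an isolated singularity is connected. ∎

We may therefore regard $\mathrm{FS}(f)=D^b(\operatorname{mod}A)$ as the derived category of representations of the quiver with arrows $\ominus\to\bullet\to\oplus$. There is one relation for each edge $\ominus\oplus$, which makes the two paths through the nodes at the ends of the corresponding edge of the divide proportional. Passing to the opposite algebra merely exchanges the two signs, so the choice of left or right modules is immaterial.

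### 2.3. An exceptional sequence

Let $\mathbf w=(i_1,\dots,i_\mu)$ be a word in the letters $1,\dots,m$. Define a graph $G(\mathbf w)$ on $\{1,\dots,\mu\}$ by joining $a<b$ whenever $i_b-i_a\in\{0,1\}$. Let $R_i$ be the increasing list of the positions of the letter $i$.

**Definition 2.4.** The word $\mathbf w$ is *admissible* if:

- (A1) every letter occurs, and the first occurrences are in the order $1,\dots,m$;
- (A2) for $1\le i<m$, it has a subsequence $(i,i,i+1)$;
- (A3) for $1<i<m$, it has a subsequence $(i,i-1,i,i+1,i)$.

Each $R_i$ is a clique. By (A1), the first element of $R_i$ is adjacent to all of $R_{i+1}$, so that $R_1\cup\dots\cup R_i$ is connected. By (A2), some element of $R_{i+1}$ has two neighbours in $R_i$. It follows that $G(\mathbf w)$ remains connected when any one vertex is removed.

**Proposition 2.5.** *There are an admissible word $\mathbf w$ and objects $E_1,\dots,E_\mu$ of $\mathrm{FS}(f)$ which, in some order $\prec$, form a full exceptional sequence with the following properties.*

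1. *For $a\prec b$, the space $\operatorname{Hom}^*(E_a,E_b)$ is one-dimensional if $a$ and $b$ are adjacent in $G(\mathbf w)$, and is zero otherwise.*
2. *If $a\prec b\prec d$ are pairwise adjacent, then $(a,b,d)$ is a cyclic rotation of their numerical order, and the composition $E_a\to E_b\to E_d$ of non-zero morphisms is non-zero.*

*Proof.* Draw the circle with diameter $[x_-,x_+]$, and represent each vertex of $\Gamma$ by a chord lying over its extent. A node is represented by a vertical chord. A negative region is represented by the chord which runs from the lower semicircle on the left to the upper semicircle on the right, and a positive region by the one which runs from upper to lower. Vertices in neighbouring rows are then adjacent exactly when their chords cross.

*One row.* The chords of the consecutive vertices $v_1,\dots,v_k$ of a row form a path through points $p_0,\dots,p_k$ of the circle. For $0<j<k$, the point $p_j$ lies on the upper semicircle exactly when the arrow between $v_j$ and $v_{j+1}$ points to the right. For $j<l$, let $M_{p_jp_l}=M_{p_lp_j}$ be the indecomposable representation supported on $v_{j+1},\dots,v_l$.

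No relation has both ends in one row. Morphisms between these modules are therefore computed in the type $A_k$ quiver of the row, and we have the usual polygon model of its derived category. In this model, disjoint chords give orthogonal objects. For a fixed point $o$, the objects $M_{op}$, ordered anticlockwise from $o$, form a full exceptional sequence. If $p$ precedes $p'$, then $\operatorname{Hom}^*(M_{op},M_{op'})$ is one-dimensional, and the cone of a non-zero morphism is a shift of $M_{pp'}$.

*Two rows.* For modules $M$ and $M'$, the space $\operatorname{Hom}^*(M,M')$ is the cohomology of
$$\bigoplus_{v}\operatorname{Hom}(M_v,M'_v)\to\bigoplus_{\text{arrows }u\to v}\operatorname{Hom}(M_u,M'_v)\to\bigoplus_{\text{relations }u\to v}\operatorname{Hom}(M_u,M'_v).$$
Every arrow or relation between different rows goes from a negative row to a neighbouring positive one. So this is the only direction in which there are morphisms between different rows.

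Let $M=M_{pq}$ and $M'=M_{p'q'}$ lie in such a pair of rows, and let $I$ be the intersection of the extents of their supports. The edges of $\Gamma$ between the two supports correspond to the cells of a subdivision of the interval $I$. Points correspond to arrows and open cells to relations. The differential has a non-zero entry for each incidence of cells, and no others. Its cohomology therefore has dimension one if the number of cells is odd, and vanishes otherwise. This number counts the crossings between the two paths of chords. We conclude that $\dim\operatorname{Hom}^*(M_{pq},M_{p'q'})$ is one if the chords $pq$ and $p'q'$ cross, and is zero otherwise.

*The word.* Label the marked points of all rows by their row, and read the labels anticlockwise. The string $\mathbf h$ appears on the lower semicircle, and its reverse on the upper one. Let $o_1,\dots,o_m$ be the first $m$ points of $\mathbf h$. Number the remaining points $1,\dots,\mu$, starting after $o_m$. Their labels form a word
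$$\mathbf w=(1,\dots,m-1)(1,\dots,m-2)\cdots(1)\;\mathbf u\;(1)(2,1)\cdots(m,\dots,1)\;\mathbf u'.$$
Condition (A1) is clear. For (A2), take $i$ from the first block, $i$ from $(i,\dots,1)$, and $i+1$ from the block after that. For (A3), take $i$ and $i-1$ from the first and second blocks, $i$ from $(i,\dots,1)$, and $i+1,i$ from the block after that.

Put $E_a=M_{o_{i_a}a}$. Order the rows with the negative ones first, and order each row numerically. This is an exceptional sequence, and it is full because it generates every simple module. For $a\in R_i$ and $b\in R_{i+1}$, the chords $o_ia$ and $o_{i+1}b$ cross exactly when $a<b$. This proves (1).

A triangle of $G(\mathbf w)$ lies in one row or in two neighbouring rows. In the second case, its elements in $R_i$ precede those in $R_{i+1}$ numerically, so either order of the two rows gives a cyclic rotation. In both cases, the triangle has two vertices $p,p'$ in one row which are consecutive in it, and the chord $pp'$ is disjoint from the chord of the third vertex. The cone $M_{pp'}$ is therefore orthogonal to the third object. So composition with $E_p\to E_{p'}$ is an isomorphism, which proves (2). ∎

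## 3. Symplectic topology of the Milnor fibre of a curve

Let $F$ be the compact Milnor fibre of $f$. The aim of this section is to show that the sequence of Proposition 2.5 determines $F$ and its monodromy.

### 3.1. From exceptional objects to curves

Grade $F$ by the unique line field for which all vanishing cycles have winding number zero [Hab, §3.1]. This line field is orientable, since the vanishing cycles are a basis of $H_1(F)$. Let $\mathcal W$ be the derived partially wrapped Fukaya category of $F$, with one stop on each boundary component [HKK, LP]. It has finite-dimensional morphism spaces and contains the compact Fukaya category. We use the following facts.

- (W1) Every indecomposable object is a graded arc, or a graded primitive closed curve with an indecomposable local system. The underlying curve is unique up to homotopy [HKK, Theorem 4.3].
- (W2) If a closed curve has a two-dimensional endomorphism algebra, then it is simple and its local system has rank one. For two such objects on non-isotopic curves, $\dim\operatorname{Hom}^*$ is the geometric intersection number [OPS], [AS, §2].
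- (W3) If $X$ is such an object, supported on a curve $c$ with primitive homology class, then $T_X$ acts on underlying curves as $\tau_c$ [Sei08, §17], [Opp].

The choice of local system in (W3) is harmless, because it extends over $F$ and can be removed by tensoring.

The inclusion $\mathcal A\subset\mathcal B$ gives an exact functor $\partial:\mathrm{FS}(f)\to\mathcal W$. The bimodule $\mathcal B/\mathcal A$ has cohomology in a single degree, and by Poincaré duality it is $A^\vee[-1]$. There is therefore a long exact sequence
$$\cdots\to\operatorname{Hom}^k(E,E')\to\operatorname{Hom}^k(\partial E,\partial E')\to\operatorname{Hom}^{1-k}(E',E)^\vee\to\cdots. \tag{4}$$

**Proposition 3.1.** *Let $E_1,\dots,E_\mu$ be any full exceptional sequence in $\mathrm{FS}(f)$. Then each $\partial E_a$ is supported on a simple closed curve $c_a$, and:*

1. *the $c_a$ form a basis of $H_1(F)$;*
2. *for $a<b$, the geometric intersection number of $c_a$ and $c_b$ is $\dim\operatorname{Hom}^*(E_a,E_b)$;*
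3. *if $a<b<d$, the three morphism spaces are one-dimensional, and their composition is non-zero, then $\tau_{c_a}(c_b)$ can be made disjoint from $c_d$;*
4. *$\tau_{c_1}\cdots\tau_{c_\mu}$ is the monodromy of $f$, up to isotopy relative to $\partial F$.*

*Proof.* By (4), we have $\operatorname{Hom}^*(\partial E_a,\partial E_a)\cong H^*(S^1)$, so $\partial E_a$ is indecomposable. Removing the stops does not change morphisms between objects generated by closed curves. After their removal, however, an arc has either zero or infinite-dimensional endomorphisms. So $\partial E_a$ is not an arc, and by (W1) and (W2) it is a simple closed curve with a rank one local system.

For a graded arc $\gamma$, the Euler characteristic of $\operatorname{Hom}^*(\gamma,X)$ is additive in $X$. When $X$ is a closed curve with a rank one local system, it is the algebraic intersection number. Since arcs span $H_1(F,\partial F)$, this defines a homomorphism $K_0(\mathrm{FS}(f))\to H_1(F)$ which sends $[E_a]$ to $[c_a]$. It sends the thimbles to the vanishing cycles, so it is an isomorphism. This gives (1).

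Statement (2) follows from the sequence (4) and (W2). In (3), the object $T_{\partial E_a}\partial E_b$ is the cone of the non-zero morphism from a shift of $\partial E_a$ to $\partial E_b$. It has no morphisms to $\partial E_d$, so (W2) and (W3) apply.

The last statement is an instance of the factorisation of the twist of a spherical functor, for which see [HLS]. We give the argument. Fix $X\in\mathcal W$. Let $Y_a\in\langle E_{a+1},\dots,E_\mu\rangle$ represent the restriction of $\operatorname{Hom}(\partial-,X)$ to this subcategory, and put $X_a=\operatorname{Cone}(\partial Y_a\to X)$. The cone $Z$ of $Y_a\to Y_{a-1}$ lies in $\langle E_a,\dots,E_\mu\rangle$ and receives no morphisms from $E_{a+1},\dots,E_\mu$. So it is a sum of shifts of $E_a$. The octahedral axiom gives a triangle
$$\partial Z\to X_a\to X_{a-1}.$$
Since $\operatorname{Hom}^*(Y_a,E_a)=0$, the sequence (4) gives $\operatorname{Hom}^*(E_a,Y_a)\cong\operatorname{Hom}^*(\partial E_a,\partial Y_a)$. By definition, $\operatorname{Hom}^*(E_a,Y_{a-1})\cong\operatorname{Hom}^*(\partial E_a,X)$. The five lemma then gives $\operatorname{Hom}^*(E_a,Z)\cong\operatorname{Hom}^*(\partial E_a,X_a)$. Thus $\partial Z\to X_a$ is the evaluation map, and $X_{a-1}\cong T_{\partial E_a}X_a$.

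As $X_\mu=X$, we obtain $T_{\partial E_1}\cdots T_{\partial E_\mu}X\cong X_0$, and the right-hand side does not depend on the exceptional sequence. Compare with the sequence of thimbles, and let $X$ range over arcs. By (W1) and (W3), the product $\tau_{c_1}\cdots\tau_{c_\mu}$ and the monodromy act in the same way on all arcs. There is a stop on every boundary component, so they are isotopic relative to $\partial F$. ∎

### 3.2. Gluing bands to a disc

**Definition 3.2.** Let $\mathbf w$ be an admissible word. A *$\mathbf w$-configuration* is a compact connected oriented surface $F$ with non-empty boundary, together with simple closed curves $c_1,\dots,c_\mu$, such that:

- the $c_a$ form a basis of $H_1(F)$;
- $c_a$ and $c_b$ have geometric intersection number one if $a$ and $b$ are adjacent in $G(\mathbf w)$, and zero otherwise;
- for each triangle of $G(\mathbf w)$, there is a cyclic rotation $(a,b,d)$ of its numerical order for which $\tau_{c_a}(c_b)$ can be made disjoint from $c_d$.

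**Proposition 3.3.** *Any two $\mathbf w$-configurations are related by an orientation-preserving diffeomorphism which matches the isotopy classes of corresponding curves.*

*Proof.* If $\mu=1$, then $F$ is an annulus. Otherwise, choose a complete hyperbolic metric without cusps on the interior of $F$, and take the $c_a$ to be geodesics.

*Step 1: triangles.* Let $(a,b,d)$ be as in the definition. The curves $c_a$ and $c_b$ fill a one-holed torus with geodesic boundary. By homological independence, $c_d$ is not contained in this torus. So it meets the torus in essential arcs disjoint from the geodesic representative of $\tau_{c_a}(c_b)$.

There is one isotopy class of such arcs. If the torus is drawn as a square with the hole at the corners and with $c_a,c_b$ as its midlines, this class is a diagonal. Consequently, the three curves have pairwise crossing lifts to the universal cover. Which diagonal occurs depends only on the handedness of a Dehn twist. The six ends therefore read $a,b,d,a,b,d$, in a direction which is the same for all triangles and all configurations. We read circles in this direction from now on.

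*Step 2: lifts.* We choose lifts $\ell_a$ of all the $c_a$, so that $\ell_a$ and $\ell_b$ cross whenever $a$ and $b$ are adjacent. Let $g_a$ generate the stabiliser of $\ell_a$. For adjacent $a$ and $b$, the lifts of $c_b$ which cross $\ell_a$ form a single $\langle g_a\rangle$-orbit.

Go through $R_1,\dots,R_m$ in turn, each in decreasing order. When we reach $v\in R_i$, its neighbours whose lifts have been chosen form the set
$$K=\{a\in R_{i-1}:a<v\}\cup\{b\in R_i:b>v\},$$
which is a clique. If $|K|\leq1$, a suitable lift clearly exists. Otherwise, for each pair $a,b\in K$, Step 1 gives a lift $\ell^{ab}$ of $c_v$ crossing $\ell_a$ and $\ell_b$. For three elements $a,b,d\in K$, we can write
$$\ell^{bd}=g_b^j\ell^{ab},\qquad \ell^{ad}=g_d^k\ell^{bd},\qquad \ell^{ab}=g_a^l\ell^{ad}.$$
Then $g_a^lg_d^kg_b^j$ stabilises a lift of $c_v$, and homological independence forces $j=k=l=0$. So all the $\ell^{ab}$ coincide, and we take this line as $\ell_v$.

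*Step 3: the disc.* Fix $v$. The set $Y=\bigcup_{a\neq v}\ell_a$ is connected, because $G(\mathbf w)\setminus\{v\}$ is. We claim that $Y$ is disjoint from $g_vY$. Suppose that $\ell_a$ meets $g_v\ell_b$. Then $a$ and $b$ are equal or adjacent, and in both cases $g_v\ell_b=g_a^j\ell_b$ for some $j$. This contradicts homological independence.

Let $I_v\subset\ell_v$ be the smallest segment containing $Y\cap\ell_v$. If $I_v$ met $g_vI_v$, then some line of $g_vY$ would cross $I_v$. That line would either meet $Y$ or separate two points of $Y$, and both are impossible. So $I_v$ embeds in $F$. Since two curves meet at most once, $\bigcup_vI_v$ embeds in $F$ as well.

Its image is connected, is null-homotopic in $F$, and contains all the crossings. Filling in the discs in the complement of a thin neighbourhood of it gives a disc $U\subset F$. The rest of $c_v$ meets no other curve, and it does not lie in a filled disc, because $c_v$ is essential. Thus $c_v\cap U$ is a single chord. Let $F_0$ be the union of $U$ with a band along the rest of each $c_v$. The inclusion $F_0\subset F$ is an isomorphism on homology, so its complement is a collar of $\partial F$.

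It remains to show that $\mathbf w$ determines the cyclic order of the ends of the chords. Let $\Pi_i$ be the increasing list of the elements of $R_{i-1}\cup R_i$, where $R_0=R_{m+1}=\emptyset$. We claim that the order is
$$\Pi_{m+1}\Pi_m\cdots\Pi_1. \tag{5}$$
By Step 1, the ends of any clique read as its increasing list, repeated twice. This proves (5) for $m=1$.

*Step 4: two rows.* By (A1), the first element $a_1$ of $R_i$ is the least element of $R_i\cup R_{i+1}$, and its chord crosses all the others. The two arcs which it cuts off therefore give two linear orders on the remaining elements. By Step 1, a crossing pair is in increasing order on both arcs. A non-crossing pair has the form $b<a$, with $b\in R_{i+1}$ and $a\in R_i$, and it appears in opposite orders on the two arcs.

If there is a non-crossing pair, then $(\min R_{i+1},\max R_i)$ is one. On one of the arcs, $\max R_i$ then precedes $\min R_{i+1}$, so that all of $R_i$ precedes all of $R_{i+1}$. On the other arc, every pair is consequently in increasing order. Whether or not there is a non-crossing pair, the two rows thus read
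$$R_{i+1}\,\Pi_{i+1}\,R_i. \tag{6}$$

*Step 5: induction.* Suppose that $2\leq i<m$, and that the first $i$ rows read $R_i\Pi_i\cdots\Pi_1$. The case $i=2$ is (6). The ends of row $i$ form two increasing runs, separated by two gaps. Let $H$ be the initial run, and $H'$ the run contained in $\Pi_i$. By (6), one of these runs is merged with a copy of $R_{i+1}$, and the other copy of $R_{i+1}$ lies in the gap before that run.

Use (A3) to choose $a'<p<a<b<a''$, with $a',a,a''\in R_i$, $p\in R_{i-1}$ and $b\in R_{i+1}$. One end of $p$ lies within $H'$, between $a'$ and $a$, and the other lies in the gap after $H'$. If $H'$ were the merged run, we would read $b,a',p,a,b,a'',p$. The chords $b$ and $p$ would then cross, which they do not. So $H$ is the merged run.

The chords of $R_1\cup\dots\cup R_{i-1}$ form a connected set, as do those of $R_{i+1}$, and the two sets are disjoint. Their ends therefore lie in complementary arcs. The first set has an end within $H'$, and the second has an end within $H$. Hence, in both gaps, the ends belonging to $R_{i+1}$ are the ones nearer to $H$. The first $i+1$ rows thus read $R_{i+1}\Pi_{i+1}\Pi_i\cdots\Pi_1$, and (5) follows. ∎

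## 4. Generators and gradings in higher dimensions

In this section $n\geq3$, and we recover $\mathrm{FS}(f)$ from $\mathcal F(V_n(f))$. The only properties of $A$ which we use are those in Lemma 2.3.

### 4.1. Suspension

Let $C$ be the directed graded category with objects $P_v^-$ and $P_v^+$, defined as follows. Each of the two families spans a copy of $A$. There are no morphisms from the $P^+$ to the $P^-$, and the morphisms from the $P^-$ to the $P^+$ form the bimodule $A\oplus A^\vee[1-n]$.

We give $C$ a second grading, called the *weight*, in which $A^\vee$ has weight one and everything else has weight zero. Let $\rho:C\to A$ be the functor which identifies the two copies of $A$ and kills $A^\vee$. Put
$$S_v=\operatorname{Cone}(e_v:P_v^-\to P_v^+).$$
The endomorphism complex of $\bigoplus S_v$ is $A\oplus A\oplus(A\oplus A^\vee[1-n])[-1]$, whose differential takes the difference of the first two components. Hence
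$$\bigoplus_{u,v}\operatorname{Hom}^*(S_u,S_v)=A\oplus A^\vee[-n] \tag{7}$$
is the trivial extension algebra, with summands of weights zero and one.

**Lemma 4.1.** *There is a fully faithful exact functor $\mathcal F(V_n(f))\to H^0\mathrm{Tw}\,C$ whose image contains the $S_v$ and is annihilated by $\rho$.*

*Proof.* We use two results of Seidel.

First, for $d\geq2$, the manifold $V_d(f)$ is the completed total space of a Lefschetz fibration with fibre $V_{d-1}(f)$, whose vanishing cycles are a distinguished basis listed twice. The matching spheres between the two copies form a distinguished basis in $V_d(f)$ [Sei10].

Second, for an exact Lefschetz fibration, the closed branes in the total space and the thimbles are objects of one $A_\infty$-category. This is generated by a basis of thimbles, which span the directed category of their vanishing cycles. A matching sphere is the cone of a non-zero degree zero morphism between its two thimbles [Sei08, §18, in particular Theorem 18.24].

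Starting from the basis of Lemma 2.3, write $\mathcal A_d\subset\mathcal B_d$ for the categories of vanishing cycles in $V_d(f)$. Let $\mathcal C_d$ be the directed category of the doubled basis in $V_{d-1}(f)$. It consists of two copies of $\mathcal A_{d-1}$, glued along the bimodule $\mathcal B_{d-1}$. Let $\partial:\mathcal C_d\to\mathcal B_{d-1}$ identify the copies.

Enlarge the fibration by appending a third copy of the basis. A closed brane $L$ in the original total space is disjoint from the new thimbles, so it is orthogonal to them in both directions. Since it receives no morphisms from them, it lies in $\mathrm{Tw}\,\mathcal C_d$. Since it has no morphisms to them, $\partial L$ has no morphisms to any vanishing cycle. But $\partial L$ is generated by the vanishing cycles, so $\partial L=0$. The derived category of a directed category is split-closed, so we obtain an embedding of $\mathcal F(V_d(f))$ into $H^0\mathrm{Tw}\,\mathcal C_d$ whose image is killed by $\partial$.

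This embedding identifies $\mathcal B_d$ with the full subcategory on the cones of the identity morphisms between the two copies. Sending the first copy to zero defines an $A_\infty$-functor $r_d:\mathcal B_d\to\mathcal A_{d-1}$. Its restriction to $\mathcal A_d$ is a quasi-isomorphism, so $\mathcal A_d\simeq A$ for all $d$.

As $n-1\geq2$, we have the retraction $r_{n-1}$. Together with the quotient map, it gives a quasi-isomorphism of bimodules
$$\mathcal B_{n-1}\simeq A\oplus(\mathcal B_{n-1}/\mathcal A_{n-1})\simeq A\oplus A^\vee[1-n].$$
The second step holds because the quotient has cohomology in a single degree, where it is $A^\vee$ by Poincaré duality. This splitting, which is also from [Sei10], identifies $\mathcal C_n$ with $C$ and $r_{n-1}\circ\partial$ with $\rho$. ∎

### 4.2. Rigid objects

A *graded twisted complex* over $C$ is one whose multiplicity spaces carry weights, and whose differential has weight zero. We write $X(w)$ for the shift in weight. It is normalised so that $\operatorname{Hom}^*_{\mathrm{gr}}(X,Y(w))$ is the weight $w$ part of $\operatorname{Hom}^*(X,Y)$.

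**Lemma 4.2.** *Let $L\in\mathrm{Tw}\,C$ satisfy $\operatorname{Hom}^1(L,L)=0$ and $\rho(L)=0$. Then $L$ is isomorphic to a graded twisted complex which lies in the triangulated subcategory generated by the $S_v(w)$.*

*Proof.* Since $C$ is directed, we may write $L=(\bigoplus_PU_P\otimes P,\,D)$, where the $U_P$ are finite-dimensional and $D$ has components only between distinct objects. Let $\mathfrak e$ be the finite-dimensional graded endomorphism algebra of $\bigoplus U_P\otimes P$. Let $\mathfrak r\subset\mathfrak e$ be the nilpotent ideal of components between distinct objects. The algebraic group $G=(\mathfrak e^0)^\times$ acts by conjugation on the affine scheme
$$\mathcal M=\{D'\in\mathfrak r^1:(D')^2=0\}.$$
The tangent space at $D$ consists of cocycles, which are coboundaries by assumption. So the orbit of $D$ is open.

The weight grading of $C$ extends this action to $G\rtimes\mathbb C^*$. For $t$ close to $1$, the point $t\cdot D$ lies in the $G$-orbit of $D$. The stabiliser of $D$ therefore surjects onto $\mathbb C^*$, and so it contains a cocharacter which lifts $t\mapsto t^k$ for some $k>0$.

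Choose homogeneous bases of the $U_P$, and let $T\subset G$ be the diagonal torus. Then $T\times\mathbb C^*$ is a maximal torus of $G\rtimes\mathbb C^*$. After conjugating $D$ by an element of $G$, we may assume that the cocharacter lies in it. This gives the $U_P$ weights in $\frac1k\mathbb Z$, for which $D$ has weight zero. The complex splits according to the weights modulo $\mathbb Z$, and we shift each summand so that they become integers.

Filtering by the weights of the $U_P$ exhibits $L$ as an iterated extension of twisted complexes $L_w$ over the weight zero part of $C$. Each $L_w$ is the cone of a morphism $X^-\to Y^+$ induced by a morphism $e:X\to Y$ in $\mathrm{Tw}\,A$, and $\rho(L_w)=\operatorname{Cone}(e)$. Since $\rho(L)=\bigoplus\rho(L_w)$ vanishes, $e$ is a quasi-isomorphism. Thus $L_w$ is isomorphic to the cone of the identity $X^-\to X^+$, which is a twisted complex built from the $S_v$. ∎

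### 4.3. Recovering the directed algebra

**Proposition 4.3.** *If $\mathcal F(V_n(f))\simeq\mathcal F(V_n(f'))$ as triangulated categories, then $\mathrm{FS}(f)\simeq\mathrm{FS}(f')$.*

*Proof.* We use primes for the data attached to $f'$. If both Milnor numbers are one, there is nothing to prove, so by symmetry we assume that $\mu'\geq2$.

By the given equivalence and Lemma 4.1, we regard the $S'_v$ as objects of $H^0\mathrm{Tw}\,C$. They are killed by $\rho$, and by (7) they have no self-morphisms of degree one. By Lemma 4.2, they have graded lifts in the subcategory generated by the $S_v(w)$. We fix such lifts. Applying the same lemma with $f$ and $f'$ exchanged shows that the $S_v$ and the $S'_v$ generate the same subcategory of $H^0\mathrm{Tw}\,C$.

*The two gradings agree.* The lifts put a weight grading on
$$\bigoplus_{u,v}\operatorname{Hom}^*(S'_u,S'_v)=A'\oplus (A')^\vee[-n].$$
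By Lemma 2.3, we can shift the lifts so that $A'$ has weight zero. The weight spaces of $(A')^\vee$ are then bimodule summands. The bimodule endomorphisms of $(A')^\vee$ form the centre of $A'$, which is $\mathbb C$. So $(A')^\vee$ has a single weight $k$.

To find $k$, put $\chi_q(X,Y)=\sum_wq^w\chi\big(\operatorname{Hom}^*_{\mathrm{gr}}(X,Y(w))\big)$. By (7), the identity
$$\chi_q(Y,X)=(-1)^nq\,\chi_{q^{-1}}(X,Y)$$
holds for the $S_v(w)$, and hence for all objects which they generate. For an edge from $u$ to $v$ in $\Gamma'$, we have $\chi_q(S'_u,S'_v)=1$ and $\chi_q(S'_v,S'_u)=(-1)^nq^k$. It follows that $k=1$.

*The two families generate the same graded category.* Let $\mathcal D$ be the unbounded derived category of weight-graded dg modules over $C$. For a graded twisted complex $X$ and $M\in\mathcal D$, the ungraded morphism space from $X$ to $M$ is $\bigoplus_w\operatorname{Hom}^*_{\mathrm{gr}}(X,M(w))$. So $M$ is right orthogonal to all $S_v(w)$ exactly when its underlying module is right orthogonal to all $S_v$. The same holds for the $S'_v$. The two families of compact objects $S_v(w)$ and $S'_v(w)$ therefore have the same right orthogonal, and so they generate the same localising subcategory $\mathcal G\subset\mathcal D$.

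*Conclusion.* By (7), all morphisms between the objects $S_v(w)[nw]$ have degree zero. They are given by $A$ for fixed $w$, by $A^\vee$ from $w$ to $w+1$, and by zero otherwise. This is the repetitive algebra $\widehat A$. By Keller's theorem on compact generators [Kel], we have $\mathcal G\simeq D(\operatorname{Mod}\widehat A)$. Since $k=1$, we also have $\mathcal G\simeq D(\operatorname{Mod}\widehat{A'})$.

Let $\mathcal G^c$ be the subcategory of compact objects. Let $\mathcal G^b$ consist of those $M\in\mathcal G$ for which $\bigoplus_w\operatorname{Hom}^*_{\mathrm{gr}}(X,M(w))$ is finite-dimensional for every $X\in\mathcal G^c$. This condition can be tested on either family of generators. So
$$D^b(\operatorname{mod}\widehat A)/K^b(\operatorname{proj}\widehat A)\;\simeq\;\mathcal G^b/\mathcal G^c\;\simeq\; D^b(\operatorname{mod}\widehat{A'})/K^b(\operatorname{proj}\widehat{A'}).$$
A repetitive algebra is self-injective, so the outer terms are the stable module categories of $\widehat A$ and $\widehat{A'}$ [Ric]. Happel's theorem [Hap] identifies the stable module category of $\widehat A$ with $D^b(\operatorname{mod}A)$ whenever $A$ has finite global dimension. Both $A$ and $A'$ are directed, so we conclude that $D^b(\operatorname{mod}A)\simeq D^b(\operatorname{mod}A')$. ∎

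## 5. Symplectic classification of Milnor fibres of corank two singularities

We now combine the results of Sections 2–4.

*Proof of Theorem 1.1.* Lemma 2.1 gives (1)⇒(2). It also allows us to assume that both $f$ and $f'$ are as in Lemma 2.2.

Suppose that (2) holds. The manifolds are simply connected, so the symplectomorphism is exact and respects gradings. It embeds the Liouville domain of $V_n(f')$ exactly in $V_n(f)$. Holomorphic polygons with boundary in an exactly embedded Liouville domain stay inside it [Sei08, Lemma 7.5], so we obtain a fully faithful functor $\mathcal F(V_n(f'))\to\mathcal F(V_n(f))$. It is essentially surjective, since every closed exact Lagrangian in $V_n(f')$ can be moved into the domain by a compactly supported Hamiltonian isotopy. This proves (2)⇒(3).

The implication (3)⇒(4) is Proposition 4.3.

Suppose that (4) holds. Proposition 2.5 gives an admissible word $\mathbf w$ and a full exceptional sequence in $\mathrm{FS}(f)$. Its image in $\mathrm{FS}(f')$ is a full exceptional sequence with the same morphisms and compositions. By parts (1)–(3) of Proposition 3.1, applied in the order $\prec$, these sequences give $\mathbf w$-configurations $(F;c_a)$ and $(F';c'_a)$ on the two Milnor fibres. Proposition 3.3 provides an orientation-preserving diffeomorphism $F\to F'$ which takes each $c_a$ to $c'_a$, up to isotopy.

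By part (4) of Proposition 3.1, each monodromy is the product of the Dehn twists about these curves in the order $\prec$. The diffeomorphism therefore conjugates one monodromy to the other, relative to the boundary. It induces a diffeomorphism between the two open books of $S^3$, taking the link of $f$ to the link of $f'$. A plane curve germ is homeomorphic, as an embedded germ, to the cone over its link, so (1) follows. ∎

*Proof of Corollary 1.3.* Du Bois and Michel [DM] constructed plane curve singularities $f$ and $f'$ of different topological types whose integral Seifert forms are isomorphic. Stabilisation changes the Seifert form only by a sign depending on the dimension. For $n\geq3$, the Seifert form classifies simple fibred links in $S^{2n+1}$ [Dur]. So the two stabilisations have isotopic links and isomorphic Milnor fibrations. By Theorem 1.1, $V_n(f)$ and $V_n(f')$ are not symplectomorphic. ∎
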